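\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbf R}
\newcommand{\HH}{\mathbf H}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}

\title{Yang--Mills energies in dimension four {\it \&} smooth metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the energies of Yang--Mills connections over a closed Riemannian four-manifold need not form a discrete set. We construct smooth metrics on the four-sphere, arbitrarily close to the round metric in $C^0$, for which the $SU(2)$-bundle of charge one carries Yang--Mills connections with energies strictly decreasing to $24\pi^2$. The metrics are explicit. As a consequence, discreteness fails in every dimension at least four and for every compact structure group with non-abelian Lie algebra.
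\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the critical values of the Yang--Mills functional in dimension four, where a sequence of solutions of bounded energy can shed bubbles. We study the force between a self-dual connection and a small anti-self-dual bubble, and the extent to which the metric controls it. There are two results.

\smallskip\noindent
{\bf I. Accumulation of energies.} We settle the discreteness problem for Yang--Mills energies over smooth four-manifolds, in the negative. The examples live on the Hopf bundle over $S^4$.

\smallskip\noindent
{\bf II. Prescribed interactions.} We construct metrics for which the Yang--Mills equation, near a certain bubble tree and under a finite symmetry group, reduces to finding critical points of a function of two variables. The leading coefficient of this function can be any germ that vanishes to infinite order.

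\subsection{The energy spectrum}
Let $P$ be a principal bundle with compact structure group over a closed Riemannian manifold. The \textbf{energy spectrum} of $P$ is the set of energies $\cE(A)$ of its smooth Yang--Mills connections. For $SU(2)$ we normalize $\cE$ so that an instanton of charge one has energy $8\pi^2$.

The energy is a polynomial in the connection. It therefore satisfies a {\L}ojasiewicz--Simon inequality for every smooth metric, analytic or not \cite{Sim83,Rad92,FM20}, and is locally constant on the space of Yang--Mills connections. In dimensions two and three, Uhlenbeck compactness \cite{Uhl82} then shows that the spectrum is closed and discrete. In dimension four, compactness fails only through bubbling, and the question becomes: \textit{are there only finitely many Yang--Mills energies below any given bound?}

\begin{mainthm}\label{thm:A}
Every $C^0$-neighborhood of the round metric on $S^4$ contains a $C^\infty$ metric with the following property. The $SU(2)$-bundle with $c_2=1$ carries smooth Yang--Mills connections $B_n$ such that
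\[
\cE(B_n)>24\pi^2 \qquad\text{and}\qquad \lim_{n\to\infty}\cE(B_n)=24\pi^2 .
\]
\end{mainthm}

A quantitative version appears below as Theorem~\ref{thm:accumulation}. Other groups and higher dimensions are treated in Corollary~\ref{cor:groups}. Our metrics are not real-analytic, and we make no claim about real-analytic metrics such as the round one.

\subsection{The effective energy of a bubble}
The connections $B_n$ are close to a self-dual connection with two small anti-self-dual instantons attached. A finite group exchanges the two instantons and confines their centers to a circle. This leaves two parameters, a position $t$ and a scale $\lambda$. Throughout the paper we write $L=\log(1/\lambda)$.

\begin{mainthm}\label{thm:B}
Let $\tau$ be a smooth function near $0\in\RR$ that vanishes to infinite order at $0$. Every $C^0$-neighborhood of the round metric on $S^4$ contains a smooth metric $g$ for which there are constants $\epsilon,C>0$ and a smooth function $W$ on $(-\epsilon,\epsilon)\times(0,\epsilon)$ such that:
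\begin{enumerate}
\item every critical value of $W$ is the energy of a smooth Yang--Mills connection for $g$ on the $SU(2)$-bundle with $c_2=1$;
\item one has
\[
-C\lambda^4L^{3/2}\ \le\ W(t,\lambda)-24\pi^2-32\pi^2\tau(t)\lambda^2\ \le\ -500\pi^2\lambda^4L .
\]
\end{enumerate}
\end{mainthm}

The proof is completed in Section~\ref{sec:reduction}.

\subsection{Motivation for the metric}
At a point, the curvature of a self-dual $SU(2)$-connection is a $3\times3$ matrix. Attaching an anti-self-dual instanton of scale $\lambda$ there produces an interaction energy proportional to $\lambda^2$ times the trace of this matrix, taken in the frame of attachment. A nonzero trace pushes the scale in one direction, and so obstructs the gluing. For the standard instanton on the round sphere, our symmetry allows only the matrices proportional to $\mathrm{diag}(\pm1,\pm1,\pm1)$, and none of these has trace zero.

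We get around this by choosing the connection first. A connection with definite curvature is self-dual for exactly one conformal structure. We can therefore prescribe the trace along an arc and read off the metric afterwards. Where the trace vanishes, the next term in the interaction has order $\lambda^4L$, and it is attractive. Over an interval where the trace is small and positive, the two terms balance at a small scale. A smooth function can have infinitely many such intervals.

\subsection{Energy gaps and non-minimal solutions}
Non-minimal Yang--Mills connections on the round sphere were found by Sibner--Sibner--Uhlenbeck \cite{SSU89} and Sadun--Segert \cite{SS92}. Parker found them for other metrics on $S^4$ \cite{Par92}. Gursky--Kelleher--Streets proved a gap theorem by which, on the round sphere, a non-minimal solution with $c_2=1$ has energy at least $24\pi^2$ \cite{GKS18}. Feehan proved that the minimal energy is isolated under a non-degeneracy hypothesis on the metric \cite{Fee16}, and his preprint \cite{Fee15} announces discreteness of the whole spectrum in dimension four. Theorem~\ref{thm:A} shows that any statement of the latter kind needs a hypothesis on the metric beyond smoothness. We know of no earlier example in which Yang--Mills energies over a closed four-manifold accumulate.

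The interaction of order $\lambda^2$ is the dipole interaction of Callan--Dashen--Gross \cite{CDG78}, which Taubes used in his variational work \cite{Tau84,Tau88}. Yin obtained necessary balancing conditions at a bubble point and used them to exclude certain bubble trees on the round sphere \cite{Yin23}. Our approximate solutions are sums in the singular gauge, as in \cite{DP84}. The recovery of a conformal structure from curvature is due to Urbantke \cite{Urb84}; see also \cite{FP09}. The plan of combining a finite-dimensional reduction with a non-analytic metric has a precedent in Brendle's examples of blow-up for the Yamabe equation \cite{Bre08}.

\subsection{Guide to the paper}
Section~\ref{sec:prelim} collects the standard facts that we use. The metric is constructed in Section~\ref{sec:metric}, and the main calculation is Proposition~\ref{prop:energy}. Sections~\ref{sec:hessian} and~\ref{sec:reduction} reduce the equation to two variables. Theorem~\ref{thm:A} is deduced in Section~\ref{sec:accumulation}, which uses only the statement of Theorem~\ref{thm:B}.

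\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We identify $\RR^4$ with the quaternions $\HH$, writing $x=x_0+x_1e_1+x_2e_2+x_3e_3$. The letters $(i,j,k)$ denote a cyclic permutation of $(1,2,3)$. The self-dual forms are spanned by
\[
\omega_i=dx_0\wedge dx_i+dx_j\wedge dx_k,\qquad |\omega_i|^2=2 .
\]
The Lie algebra of $SU(2)$ is $\fg=\im\HH$, with orthonormal basis $e_1,e_2,e_3$ and bracket $[a,b]=2\,a\times b$. We write $F_A=dA+A\wedge A$ and $[A\wedge B]=A\wedge B+B\wedge A$. Finite groups will act on adjoint bundles, so that no lifts to $SU(2)$ need to be chosen.

Pointwise inner products are written $\langle\ ,\ \rangle$. The $L^2$ inner product is $(\ ,\ )$, with norm $\|\cdot\|$. The $L^p$ norm is $\|\cdot\|_p$, and $L^p_k$ is the Sobolev space with $k$ derivatives in $L^p$. On a closed oriented four-manifold,
\begin{equation}\label{eq:CW}
\cE(A)=2\|F_A\|^2=8\pi^2c_2+4\|F_A^+\|^2=-8\pi^2c_2+4\|F_A^-\|^2 .
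\end{equation}
Put $\Omega=\sum_i e_i\omega_i$. The \textbf{trace} of a $\fg$-valued $2$-form $F$ on $\RR^4$ is
\[
\Tr F=\tfrac12\langle F,\Omega\rangle .
\]
Thus $\sum f_ie_i\omega_i$ has trace $f_1+f_2+f_3$. The trace of a curvature form depends on the trivialization.

\subsection{Conformal structures from curvature}\label{sec:urbantke}
On an oriented four-dimensional vector space, the assignment $[g]\mapsto\Lambda^+_g$ is a diffeomorphism from conformal structures to the $3$-planes in $\Lambda^2$ on which the wedge product is positive definite \cite[Section~1.1]{DK90}. Suppose the three components of the curvature of an $SU(2)$-connection span such a plane at each point of an open set. Then, given a volume form, there is a unique smooth metric on that set with this volume form for which the connection is self-dual.

\subsection{The 't Hooft ansatz}
Let $\rho$ be a positive smooth function on an open subset of $\RR^4$. Put $w_\mu=\partial_\mu\rho/(2\rho)$ for $0\le\mu\le3$, and $\vec w=\sum_i w_ie_i$. Following \cite{CF77,JNR77}, define
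\[
A_\rho=\vec w\,dx_0+\sum_i(\vec w\times e_i-w_0e_i)\,dx_i .
\]

\begin{lemma}\label{lem:thooft}
With $\Delta=\sum\partial_\mu^2$, the curvature of $A_\rho$ has components
\begin{align*}
F_{0i}&=-\partial_i\vec w+2w_i\vec w+(\partial_0\vec w-2w_0\vec w)\times e_i-(\partial_0w_0+2|\vec w|^2)e_i,\\
F_{jk}&=F_{0i}+\frac{\Delta\rho}{2\rho}\,e_i .
\end{align*}
At a point where $\Delta\rho=0$, the curvature is self-dual and
\begin{equation}\label{eq:trace}
\Tr F=-2\partial_0w_0+2w_0^2-2|\vec w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expand $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+2A_\mu\times A_\nu$ using the identities
\[
\partial_\mu w_\nu=\partial_\nu w_\mu,\qquad (\vec w\times e_j)\times(\vec w\times e_k)=w_i\vec w,\qquad \sum_\mu(\partial_\mu w_\mu+2w_\mu^2)=\frac{\Delta\rho}{2\rho}.
\]
This gives the two formulas. The first of them yields $\sum_i\langle F_{0i},e_i\rangle=-3\partial_0w_0-\sum_i\partial_iw_i-4|\vec w|^2$, and the last identity turns this into \eqref{eq:trace}.
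\end{proof}

\subsection{The standard instantons}\label{sec:instantons}
Let $r=|x|$ and $\sigma_i=r^{-2}\iota_x\omega_i$, where $\iota_x$ is contraction with the radial vector field. Set
\[
\vartheta=r^{-2}\im(x\,d\bar x)=-\sum_ie_i\sigma_i,\qquad \xi=\frac{\lambda^2}{\lambda^2+r^2},\qquad I_\lambda=\xi\vartheta .
\]
Then $I_\lambda$ is the anti-self-dual instanton of scale $\lambda$ in the singular gauge. The gauge transformation $x/|x|$ carries it to the smooth form $\im(\bar x\,dx)/(\lambda^2+r^2)$. We have
\begin{equation}\label{eq:sigma}
|F_{I_\lambda}|=\frac{\sqrt{24}\,\lambda^2}{(\lambda^2+r^2)^2},\qquad
(\sigma_j\wedge\sigma_k)^+=\frac{\omega_i}{2r^2},\qquad
(\vartheta\wedge\vartheta)^+=\frac{\Omega}{r^2}.
\end{equation}
We write $I$ for $I_1$, regarded as a smooth connection on $\RR^4$. The following description of its zero modes is classical \cite{BCGW77}.

\begin{lemma}\label{lem:kernel}
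The solutions $b\in L^4(\RR^4)$ of $d_I^*b=0$, $d_I^+b=0$ form an eight-dimensional space. It is spanned by the forms $\iota_vF_I$, where $v$ is a translation, the dilation, or a rotation with self-dual derivative.
\end{lemma}

\begin{proof}
The eight listed forms are independent solutions. The complexified system consists of two copies of the Dirac equation coupled to the adjoint bundle. An $L^4$ solution is $O(1/r)$ by interior estimates. By conformal covariance it gives harmonic spinors on $S^4\setminus\{\infty\}$ of growth $O(\mathrm{dist}(\cdot,\infty)^{-2})$, and such a singularity is removable. On $S^4$ the coupled Dirac operator has index $4$, and its cokernel vanishes by the Weitzenb\"ock formula.
\end{proof}

Let $A_0$ be the Levi-Civita connection on the bundle $\Lambda^+$ of the round sphere, viewed as an $SU(2)$-connection on a bundle $P_0$. It is self-dual and $SO(5)$-invariant, and $c_2(P_0)=-1$. The kernel of $(d_{A_0}^*,d_{A_0}^-)$ is the standard five-dimensional representation of $SO(5)$ \cite{AHS78}. In stereographic coordinates and a suitable frame, $A_0=\im(x\,d\bar x)/(1+r^2)$, so its curvature at the origin is $-2\Omega$.

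\subsection{Second variation {\it \&} regularity}\label{sec:analysis}
For a smooth connection $T$ on a closed four-manifold and an adjoint-valued $1$-form $b$, put
\[
\|b\|_T^2=\|\nabla_Tb\|^2+\|b\|^2 .
\]
By the Kato and Sobolev inequalities, $\|b\|_4\le C\|b\|_T$ with $C$ independent of $T$. Define
\[
Q_T(b)=\|d_Tb\|^2+2(F_T,b\wedge b)+\|d_T^*b\|^2 .
\]
When $d_T^*b=0$, the quadratic part of $\cE(T+b)$ is $2Q_T(b)$. The Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
Q_T(b)=\|\nabla_Tb\|^2+R_T(b),\qquad R_T(b)=\int\Ric(b,b)+4(F_T,b\wedge b).
\end{equation}
If $F_T^\pm=0$, then \eqref{eq:CW} gives
\begin{equation}\label{eq:squares}
Q_T(b)=2\|d_T^\pm b\|^2+\|d_T^*b\|^2 .
\end{equation}
By cutting off, \eqref{eq:weitz} and \eqref{eq:squares} also hold for $T=I$ on $\RR^4$ whenever $b\in L^4$ and $\nabla_Ib\in L^2$.

We will use the usual regularity statement at the critical exponent; compare \cite{Uhl82}.

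\begin{lemma}\label{lem:regularity}
If $a\in L^2_1$ satisfies $d_T^*a=0$ and $T+a$ is a critical point of $\cE$, then $a$ is smooth.
\end{lemma}

\begin{proof}
Locally the equation is $\Delta a+a\#\nabla a+a\#a\#a\in L^2$, where $\Delta$ is the Laplacian of the metric and $\#$ denotes contractions with smooth coefficients. On a small ball, $\|a\|_4$ is small. The operator $b\mapsto\Delta b+a\#\nabla b+a\#a\#b$ with Dirichlet conditions is then invertible from $L^q_1$ to $L^q_{-1}$ for both $q=2$ and $q=3$. Apply this to a cutoff of $a$. Since $L^2\subset L^3_{-1}$, we get $a\in L^3_1$ locally. This is subcritical, and elliptic bootstrapping applies.
\end{proof}

\section{Gluing on a perturbed sphere}\label{sec:gluing}

In this section we prove Theorem~\ref{thm:B}. The function $\tau$ is fixed throughout.

\subsection{The metric}\label{sec:metric}
View $S^4$ as the unit sphere in $\HH\oplus\RR$, and let $p=(0,1)$. Let $V\cong(\ZZ/2)^2$ be the group generated by the maps $(y,z)\mapsto(e_iye_i^{-1},z)$, and let $s(y,z)=(-\bar y,-z)$. The group
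\[
\Gamma=V\times\langle s\rangle\subset SO(5)
\]
fixes no nonzero vector. The subgroup $V$ fixes $p$, and $s$ exchanges $p$ with $-p$. Everything that we construct near $p$ will be $V$-invariant, and is understood to be copied to $-p$ by $s$.

Use stereographic coordinates $x$ centered at $p$, and scale the round metric $g_0$ to be Euclidean at $x=0$. The group $V$ acts by conjugation on both $x$ and $\fg$. Its fixed set in the chart is the real line, which we call the \textbf{axis}. We conjugate the frame of Section~\ref{sec:instantons} by $e_1$. This leaves the action of $V$ unchanged, and gives
\[
F_{A_0}(0)=-2e_1\omega_1+2e_2\omega_2+2e_3\omega_3 .
\]

Let $u$ solve $u''=\frac12\tau u$ with $u(0)=1$ and $u'(0)=0$, and put $h=u^{-2}$. Then $h-1$ vanishes to infinite order at $0$. Near the origin, define
\[
\rho(x)=h(x_0)-\tfrac12h''(x_0)x_1^2+4x_1^2-2x_2^2-2x_3^2,\qquad\text{so that}\qquad \Delta\rho=-\tfrac12h''''(x_0)x_1^2 .
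\]
The connection $A_\rho$ is $V$-invariant and vanishes at the origin. On the axis we have $\Delta\rho=0$, $\vec w=0$ and $w_0=-u'/u$. At the origin, $\rho$ agrees to infinite order with a harmonic polynomial independent of $x_0$. Lemma~\ref{lem:thooft} therefore gives
\begin{gather}
F_{A_\rho}(0)=\Phi:=\sum_if_ie_i\omega_i,\qquad (f_1,f_2,f_3)=(-4,2,2),\label{eq:Phi}\\
\Tr F_{A_\rho}(t)=2u''(t)/u(t)=\tau(t)\qquad\text{for $t$ on the axis},\label{eq:axis}\\
\Tr F_{A_\rho}(x)=-2\sum_if_i^2x_i^2+O(|x|^4).\label{eq:taylor}
\end{gather}
Note that $\sum f_i=0$ and $\sum f_i^2=24$.

For small $\delta>0$, choose a radial cutoff $0\le\chi\le1$ that equals $1$ near the origin, is supported in $|x|<\delta$, and satisfies $|x|\,|d\chi|\le\delta$. A slowly varying function of $\log|x|$ will do. Define a $\Gamma$-invariant connection on $P_0$ by
\[
A=(1-\chi)A_0+\chi A_\rho .
\]
Both $A_0$ and $A_\rho$ are $O(|x|)$, so on $|x|<\delta$ we have
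\[
F_A=-(2+2\chi)e_1\omega_1+2e_2\omega_2+2e_3\omega_3+O(\delta).
\]
The components of $F_A$ thus span a $3$-plane within $O(\delta)$ of $\Lambda^+_{g_0}$.

\begin{definition}
Let $g$ be the metric on $S^4$ that has the round volume form and makes $A$ self-dual.
\end{definition}

By Section~\ref{sec:urbantke}, the metric $g$ is smooth and $\Gamma$-invariant. It is round outside two balls of radius $\delta$, and $\|g-g_0\|_{C^0}=O(\delta)$. From now on, adjoints and self-dual parts refer to $g$ unless we say otherwise.

\begin{lemma}\label{lem:rigid}
If $\delta$ is small, the only $\Gamma$-invariant $b\in L^2_1$ with $d_A^*b=0$ and $d_A^-b=0$ is $b=0$.
\end{lemma}

\begin{proof}
Let $D_0=(d_{A_0}^*,d_{A_0}^-)$ be the operator for the round metric. Its kernel has no nonzero $\Gamma$-invariant vector, so $\|b'\|_{A_0}\le C\|D_0b'\|$ for invariant $b'$. Given $b$, choose an invariant $\phi$ such that $b'=b-d_A\phi$ is annihilated by the round adjoint of $d_A$. Since $F_A^-=0$, we still have $d_A^-b'=0$. Both $A-A_0$ and $g-g_0$ are uniformly $O(\delta)$, so $\|D_0b'\|\le C\delta\|b'\|_{A_0}$. Hence $b'=0$ for small $\delta$. Now $b=d_A\phi$ and $d_A^*b=0$ force $b=0$.
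\end{proof}

Fix such a $\delta$, small enough that $g$ lies in the given neighborhood of $g_0$. All later constants may depend on $g$.

\subsection{Approximate solutions {\it \&} their energy}\label{sec:approx}
Fix $r_0>0$ with $A=A_\rho$ on $|x|\le2r_0$. Let $m=(t,\lambda)$ be close to $(0,0)$, with $\lambda>0$. Regard $t$ as a point of the axis. From now on $r=|x-t|$, and $\sigma_i$, $\vartheta$, $\xi$ and $I_\lambda$ are centered at $t$. Constants are independent of $m$.

On the ball $U=\{r<r_0\}$ we use the \textbf{radial trivialization}, obtained from the given frame at $t$ by $A$-parallel transport along straight rays. It is $V$-equivariant and depends smoothly on $t$. In this trivialization,
\begin{equation}\label{eq:radial}
A=\tfrac12r^2\sum_if_ie_i\sigma_i+O(\varepsilon r),\qquad\text{where }\varepsilon=|t|+r .
\end{equation}
Let $\beta(r)$ be a fixed cutoff that equals $1$ for $r\le r_0/2$ and is supported in $U$. Let $\gamma$ be a fixed smooth function of $r/\lambda^2$ that vanishes for $r\le\lambda^2$ and equals $1$ for $r\ge2\lambda^2$.

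\begin{definition}
The connection $T=T_m$ equals $A$ outside $U\cup sU$. In the radial trivialization over $U$, it is
\[
T=\gamma A+J,\qquad J=\beta I_\lambda .
\]
\end{definition}

Near $t$ we have $T=I_\lambda$. So $T$ extends to a smooth $\Gamma$-invariant connection on a bundle $P_m$ with $c_2=-1+2=1$. This bundle is identified with $P_0$ away from the two centers.

\begin{proposition}\label{prop:energy}
The energy of $T_m$ is
\[
\cE(T_m)=24\pi^2+32\pi^2\tau(t)\lambda^2-576\pi^2\lambda^4L+O\bigl(\lambda^4(1+|t|L)\bigr).
\]
Its first variation satisfies $|d\cE(T_m)b|\le C\lambda^2L^{3/4}\|b\|_{T_m}$.
\end{proposition}

\begin{proof}
Put $G=F_T^+-F_A$. Since $\|F_A\|^2=4\pi^2$ and there are two bubbles, \eqref{eq:CW} gives
\begin{equation}\label{eq:excess}
\cE(T)=24\pi^2+8\int_U\bigl(2\langle F_A,G\rangle+|G|^2\bigr).
\end{equation}
For $r\ge2\lambda^2$ we have
\[
G=(F_J+[A\wedge J])^+=(d_AJ+J\wedge J)^+ .
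\]
For $r\le2\lambda^2$ the two sides differ by a bounded form, because $A=O(r)$ and $J=O(1/r)$. We will see that the right side is bounded. Replacing $G$ by it therefore changes \eqref{eq:excess} by $O(\lambda^8)$, and we make this replacement.

\smallskip\noindent
{\sc Comparison with the flat metric.}
The integrals are conformally invariant, so we measure sizes in the Euclidean metric. On $U$ we have $|\Delta\rho|\le C\varepsilon r^2$. By Lemma~\ref{lem:thooft}, the Euclidean anti-self-dual part of $F_A$ is $O(\varepsilon r^2)$. Hence the Hodge star of $g$ on $2$-forms differs from the Euclidean one by $O(\varepsilon r^2)$. Write $\mathrm{Err}$ for any quantity that is $O(\lambda^4(1+|t|L))$. Integration in polar coordinates gives
\begin{equation}\label{eq:integrals}
\int_U\frac{\beta^2\xi^2}{r^2}=\pi^2\lambda^2+O(\lambda^4),\qquad
\int_U\beta^2\xi^2=2\pi^2\lambda^4L+O(\lambda^4),\qquad
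\int_U\varepsilon\xi^2=\mathrm{Err}.
\end{equation}

\smallskip\noindent
{\sc The quadratic term.}
Where $\beta=1$, the form $F_J$ is anti-self-dual for the Euclidean metric and has size $O(\xi/r^2)$. Elsewhere on $U$ it is $O(\lambda^2)$. In both regions $F_J^+=O(\varepsilon\xi)$. By \eqref{eq:radial} and the relation $f_j+f_k=-f_i$,
\[
[A\wedge\vartheta]=r^2\sum_if_ie_i\,\sigma_j\wedge\sigma_k+O(\varepsilon).
\]
With \eqref{eq:sigma}, this gives $G=\frac12\beta\xi\Phi+O(\varepsilon\xi)$. Since $|\Phi|^2=48$,
\begin{equation}\label{eq:quadratic}
\int_U|G|^2=24\pi^2\lambda^4L+\mathrm{Err}.
\end{equation}

\smallskip\noindent
{\sc The linear term.}
The form $F_A$ is self-dual and $d_A$-closed, so $\int_U\langle F_A,d_AJ\rangle=0$ by Stokes' theorem. There is no boundary term at the center, because $J=O(1/r)$. By \eqref{eq:sigma} and the comparison of metrics,
\[
\int_U2\langle F_A,G\rangle=\int_U2\langle F_A,J\wedge J\rangle=4\int_U\frac{\beta^2\xi^2}{r^2}\Tr F_A+\mathrm{Err},
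\]
where the trace is taken in the radial trivialization. By \eqref{eq:axis} and Taylor's theorem, the mean of this trace over the sphere of radius $r$ about $t$ is
\[
\tau(t)+\kappa(t)r^2+O(r^3)
\]
for a smooth function $\kappa$.

At $t=0$ the radial trivialization differs from the original one by $\exp\phi$ with $\phi=O(r^2)$, because $A_\rho=O(r)$. Since $\langle[\phi,e_i],e_i\rangle=0$ and $\Phi$ is diagonal, this changes the trace only by $O(r^3)$. The spherical mean of $x_i^2$ is $r^2/4$, so \eqref{eq:taylor} gives $\kappa(0)=-12$. It follows from \eqref{eq:integrals} that
\begin{equation}\label{eq:linear}
\int_U2\langle F_A,G\rangle=4\pi^2\tau(t)\lambda^2-96\pi^2\lambda^4L+\mathrm{Err}.
\end{equation}
Substituting \eqref{eq:quadratic} and \eqref{eq:linear} in \eqref{eq:excess} proves the first assertion.

\smallskip\noindent
{\sc The first variation.}
For smooth $b$ we have $(F_A,d_Ab)=0$, again by Stokes' theorem on the complement of the centers. Hence, with the original $G$,
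\[
d\cE(T)b=8(F_T^+,d_Tb)=8(G,d_Tb)+8\bigl(F_A,[(T-A)\wedge b]\bigr).
\]
By \eqref{eq:quadratic}, $\|G\|\le C\lambda^2L^{1/2}$. The bound $|T-A|\le C\xi/r$ gives $\|T-A\|_{4/3}\le C\lambda^2L^{3/4}$. H\"older's inequality finishes the proof.
\end{proof}

We record three further properties of the family $T_m$. To \textbf{rescale} means to pull back by $y\mapsto t+\lambda y$, in the gauge in which $I_\lambda$ is smooth.

First, as $m\to(0,0)$, the connections $T_m$ converge to $A$ smoothly away from $\pm p$, and their rescalings converge to $I$ in $C^2_{\mathrm{loc}}$. Indeed, the rescaling of $\gamma A$ is supported in $|y|\ge\lambda$, and on bounded sets its $n$th derivatives are $O(\lambda^2|y|^{1-n})$. On $U$ we also have
\begin{equation}\label{eq:curvature}
|F_T|\le C+C\lambda^2(\lambda^2+r^2)^{-2}.
\end{equation}

Second, sections $\phi$ of the adjoint bundle satisfy
\begin{equation}\label{eq:poincare}
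\|\phi\|_4\le C\|d_T\phi\| .
\end{equation}
To see this, note that the Kato and Sobolev inequalities bound the $L^4$ distance from $|\phi|$ to a constant. The constant is controlled on a fixed ball where $T=A_0$, since $A_0$ has no nonzero parallel section there.

Third, we can differentiate in $m$. A dot denotes either $\lambda\partial_t$ or $\lambda\partial_\lambda$. For $m'$ close to $m$, both $P_{m'}$ and $P_m$ are obtained by gluing $P_0$ to a trivial bundle over the annulus $\lambda/2\le r\le\lambda$ and over its image under $s$. The transition functions differ by $\exp\psi$, where $\psi$ is equivariant and vanishes at $m'=m$. After rescaling, $\dot\psi$ is bounded together with its derivatives. Cutting off $\psi$ identifies $P_{m'}$ with $P_m$ equivariantly, by the identity where $r\ge\lambda$. With this identification, the rescaling of $\dot T$ is bounded in $C^1_{\mathrm{loc}}$, and $|\dot T|\le C\lambda^2(\lambda+r)^{-3}$ on $U$. In particular
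\begin{equation}\label{eq:Tdot}
\|\dot T\|\le C\lambda .
\end{equation}

\subsection{Nondegeneracy}\label{sec:hessian}
The group $V$ fixes no nonzero rotation, and it fixes only the translations along the axis. So the $V$-invariant solutions in Lemma~\ref{lem:kernel} are spanned by $\iota_{v_1}F_I$ and $\iota_{v_2}F_I$, where $v_1=\partial/\partial y_0$ and $v_2$ is the dilation.

Choose a nonzero, nonnegative, radially nonincreasing bump function $\zeta$ on $\RR^4$, and put $\zeta_1=y_0\zeta$ and $\zeta_2=\zeta$. For $l,n\in\{1,2\}$, conformal invariance gives
\[
N_{ln}:=\int\zeta_l\,\langle F_I,d_I(\iota_{v_n}F_I)\rangle=-\frac12\int(v_n\zeta_l)\,|F_I|^2 .
\]
This matrix is diagonal by parity in $y_0$. Its diagonal entries are nonzero, because $|F_I|$ and $\zeta$ decrease radially. Thus $N$ is invertible.

Transplant $\zeta_l$ to the two bubbles by $y=(x-t)/\lambda$ and by $s$, and define
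\[
Z_l=d_T^*(\zeta_lF_T).
\]
Since $\langle F_T,[F_T,\phi]\rangle=0$ for every $\phi$, and by the $C^2$ convergence above,
\begin{equation}\label{eq:Z}
d_T^*Z_l=0,\qquad\|Z_l\|\le C/\lambda .
\end{equation}
Let $K_m$ be the space of $\Gamma$-invariant $b\in L^2_1$ with $d_T^*b=0$ and $(Z_1,b)=(Z_2,b)=0$.

\begin{proposition}\label{prop:coercive}
There is $c>0$ such that $Q_{T_m}(b)\ge c\|b\|_{T_m}^2$ for all $b\in K_m$ and all $m$ close to $(0,0)$.
\end{proposition}

\begin{proof}
Otherwise there are $m_\nu\to(0,0)$ and $b_\nu\in K_{m_\nu}$ of norm $1$ with $\limsup Q(b_\nu)\le0$. Here and below we omit the subscript $T_{m_\nu}$. The $b_\nu$ are bounded in $L^4$. After passing to a subsequence, they converge weakly in $L^2_{1,\mathrm{loc}}$ away from $\pm p$ to a form $b'$, and their rescalings converge in the same sense to a form $b''$ on $\RR^4$. Both limits lie in $L^4$ and have covariant derivative in $L^2$. In particular $b'$ extends to an $L^2_1$ form on $S^4$.

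By \eqref{eq:curvature}, the $L^2$ norm of $1+|F_T|$ over the neck $R\lambda\le r\le1/R$ tends to $0$ as $R\to\infty$, uniformly in $\nu$. Using the $L^4$ bound on the necks and Rellich's theorem elsewhere, we obtain
\[
R(b_\nu)\to R_A(b')+2R_I(b''),\qquad\|b_\nu\|\to\|b'\| .
\]
The gradient term in \eqref{eq:weitz} is lower semicontinuous, so $Q_A(b')+2Q_I(b'')\le0$. By \eqref{eq:squares}, both terms vanish.

Lemma~\ref{lem:rigid} now gives $b'=0$. By Lemma~\ref{lem:kernel}, the form $b''$ is a combination of $\iota_{v_1}F_I$ and $\iota_{v_2}F_I$. The constraints pass to the limit and say that $\int\zeta_l\langle F_I,d_Ib''\rangle=0$ for $l=1,2$. As $N$ is invertible, $b''=0$. Hence $R(b_\nu)\to0$ and $\|b_\nu\|\to0$, so that $Q(b_\nu)\to1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:reduction}
We take $m$ close enough to $(0,0)$ for each of the following steps.

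\smallskip\noindent
{\sc The function $W$.}
The function $a\mapsto\cE(T_m+a)$ is a polynomial of degree four. Its cubic and quartic parts are $4(d_Ta,a\wedge a)$ and $2\|a\wedge a\|^2$, and the associated multilinear forms are bounded for $\|\cdot\|_T$ uniformly in $m$. By Proposition~\ref{prop:coercive}, the function is uniformly convex on a ball in $K_m$ of radius independent of $m$. By Proposition~\ref{prop:energy}, its derivative at the center has norm $O(\lambda^2L^{3/4})$. It therefore has a unique minimizer $a_m$ in this ball, and
\begin{equation}\label{eq:minimizer}
\|a_m\|_T\le C\lambda^2L^{3/4},\qquad \cE(T_m)-C\lambda^4L^{3/2}\le\cE(T_m+a_m)\le\cE(T_m).
\end{equation}
Define $W(m)=\cE(T_m+a_m)$. Assertion (2) follows from \eqref{eq:minimizer} and Proposition~\ref{prop:energy}.

The space $K_m$ is the kernel of the map $b\mapsto(d_T^*b,(Z_1,b),(Z_2,b))$ from invariant $L^2_1$ forms to the sum of $\RR^2$ and the invariant $L^2$ sections. This map depends smoothly on $m$. It is onto, because $d_T^*d_T$ is invertible by \eqref{eq:poincare}, and the $Z_l$ are coclosed and independent. By the implicit function theorem, $a_m$ and $W$ are smooth in $m$.

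\smallskip\noindent
{\sc The multipliers.}
Write $a=a_m$ and $B=T+a$. There are an invariant section $\phi\in L^2$ and a vector $\mu\in\RR^2$ such that
\begin{equation}\label{eq:lagrange}
d\cE(B)b=(\phi,d_T^*b)+\sum_l\mu_l(Z_l,b)
\end{equation}
for all invariant $b$. By gauge invariance, the left side vanishes on $b=d_B\psi$ for smooth invariant $\psi$. Using \eqref{eq:Z}, we get
\begin{equation}\label{eq:phi}
(\phi,d_T^*d_B\psi)=-\sum_l\mu_l(Z_l,[a,\psi]).
\end{equation}
By \eqref{eq:poincare} and the smallness of $\|a\|_4$, the bilinear form $(d_T\phi,d_B\psi)$ is uniformly coercive on $L^2_1$. The Lax--Milgram theorem gives a solution of \eqref{eq:phi} in $L^2_1$. It is the only solution in $L^2$. Indeed, since $d_T^*a=0$ and $a\in L^4$, the operator $d_T^*d_B\colon L^2_2\to L^2$ is a compact perturbation of $d_T^*d_T$. It is injective by coercivity, and hence onto. So $\phi\in L^2_1$, and taking $\psi=\phi$ gives
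\begin{equation}\label{eq:phibound}
\|\phi\|_4+\|d_T\phi\|\le C|\mu|\,\lambda^{-1}\|a\|_T .
\end{equation}

\smallskip\noindent
{\sc Critical points.}
Suppose that $m$ is a critical point of $W$. Then $d\cE(B)(\dot T+\dot a)=0$ for both choices of the dot. Differentiating the constraints on $a$ gives
\[
(\phi,d_T^*\dot a)=-([\dot T,\phi],a),\qquad (Z_l,\dot a)=-(\dot Z_l,a).
\]
Substituting these in \eqref{eq:lagrange}, we find
\begin{equation}\label{eq:natural}
\sum_l\mu_l(Z_l,\dot T)=-(d_T\phi,\dot T)+([\dot T,\phi],a)+\sum_l\mu_l(\dot Z_l,a).
\end{equation}
The first two terms on the right are $O(|\mu|\,\|a\|_T)$, by \eqref{eq:Tdot} and \eqref{eq:phibound}. The quantity $(\dot Z_l,a)$ is the derivative of $\int\zeta_l\langle F_T,d_Ta\rangle$ with $a$ held fixed. After rescaling, $\dot\zeta_l$, $\dot T$ and $\dot F_T$ are bounded on the support of $\zeta_l$. So the last term is also $O(|\mu|\,\|a\|_T)$.

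On the left, $(Z_l,\dot T)=\int\zeta_l\langle F_T,\dot F_T\rangle$. This is independent of the identification of bundles. As $m\to(0,0)$ it converges to $-2N_{l1}$ for $\lambda\partial_t$, and to $-2N_{l2}$ for $\lambda\partial_\lambda$. Since $N$ is invertible and $\|a\|_T\to0$, equation \eqref{eq:natural} forces $\mu=0$. Then $\phi=0$ by \eqref{eq:phibound}.

Thus $d\cE(B)$ vanishes on invariant forms, and by averaging over $\Gamma$ it vanishes on all forms. By Lemma~\ref{lem:regularity}, $B$ is a smooth Yang--Mills connection. Its energy is $W(m)$, which proves assertion (1). \qed

\section{Accumulation of Yang--Mills energies}\label{sec:accumulation}

\subsection{Proof of Theorem~\ref{thm:A}}
It remains to choose a function $\tau$ that changes sign infinitely often.

\begin{theorem}\label{thm:accumulation}
Let $g$ be a metric given by Theorem~\ref{thm:B} for $\tau(t)=e^{-1/t^2}\sin(1/t)$. For every large $n$ there is a smooth Yang--Mills connection $B_n$ on the $SU(2)$-bundle with $c_2=1$ such that
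\[
\cE(B_n)=24\pi^2+\exp\bigl(-8\pi^2n^2+O(n)\bigr).
\]
\end{theorem}

\begin{proof}
Let $S_n$ be the interval where $2n\pi\le1/t\le(2n+1)\pi$. The function $\tau$ vanishes at its endpoints and is positive inside. Its maximum $\tau_n$ on $S_n$ satisfies $\log\tau_n=-4\pi^2n^2+O(n)$. For large $n$, the rectangle
\[
D_n=S_n\times(0,\sqrt{\tau_n}\,]
\]
lies in the domain of $W$, and $L\ge1$ on it.

The upper bound in Theorem~\ref{thm:B} shows that $W<24\pi^2$ on the two vertical sides of $D_n$ and on its top side. It also gives $W-24\pi^2\le32\pi^2\tau_n\lambda^2$ on all of $D_n$, and this bound tends to $0$ with $\lambda$.

Now take $t\in S_n$ with $\tau(t)=\tau_n$, and take $\lambda^2=\tau_n/(\log\tau_n)^2$. For large $n$, the lower bound in Theorem~\ref{thm:B} gives
\[
W(t,\lambda)-24\pi^2\ \ge\ \lambda^2\bigl(32\pi^2\tau_n-C\lambda^2L^{3/2}\bigr)\ \ge\ \frac{\tau_n^2}{(\log\tau_n)^2}\ >\ 0 .
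\]
So $W$ attains its supremum over $D_n$ at an interior point. By Theorem~\ref{thm:B}, this supremum is the energy of a smooth Yang--Mills connection $B_n$, and
\[
\frac{\tau_n^2}{(\log\tau_n)^2}\ \le\ \cE(B_n)-24\pi^2\ \le\ 32\pi^2\tau_n^2 .\qedhere
\]
\end{proof}

\begin{remark}
The energy is locally constant on the moduli space of Yang--Mills connections. For these metrics, the part of that moduli space with $c_2=1$ and energy below $25\pi^2$ therefore has infinitely many connected components.
\end{remark}

\subsection{Other groups {\it \&} higher dimensions}

\begin{corollary}\label{cor:groups}
Let $G$ be a compact Lie group whose Lie algebra is non-abelian and carries an invariant inner product, and let $d\ge4$. There is a principal $G$-bundle over a closed smooth Riemannian $d$-manifold whose energy spectrum has a finite accumulation point.
\end{corollary}

\begin{proof}
Choose a nontrivial homomorphism $SU(2)\to G$. Extension of the structure group preserves the Yang--Mills equation. It multiplies all energies by one positive constant, because an invariant inner product on $\fg$ is unique up to scale. Pulling back to the Riemannian product of $(S^4,g)$ with a flat torus of dimension $d-4$ also preserves the equation, and multiplies all energies by the volume of the torus. Apply both operations to the connections $B_n$.
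\end{proof}

\end{document}
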